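\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\St}{\operatorname{St}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{propo}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Conjugacy of quasi-aperiodic sofic shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to conjugacy the sofic shifts that are quasi-aperiodic, meaning that words of a common length never form a nontrivial group in the syntactic semigroup. This class contains all shifts of finite type, reducible or not, all sofic shifts with star-free language, and all countable sofic shifts. We determine which isomorphisms of the invariant lift, and deduce that conjugacy is decidable in this class. In particular, one can decide whether two Cuntz--Krieger algebras are stably isomorphic by a map respecting the gauge actions and the diagonals.
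\end{abstract}
\maketitle

\section{Introduction}

A classification of objects presented by graphs should provide an invariant, say which of its isomorphisms lift, and explain by moves why two graphs present the same object. Eilers, Ruiz and S{\o}rensen did this for amplified graph $C^*$-algebras \cite{ERS}, and later, with Restorff, for all unital graph $C^*$-algebras \cite{ERRS}.

Much less is known if stable isomorphisms must respect the gauge action and the diagonal. For finite graphs without sinks or sources, the resulting relation is conjugacy of the edge shifts \cite{CR}. Allowing labels on the edges leads from shifts of finite type to sofic shifts, and for both classes three questions arise.
\begin{enumerate}
\item[A.] Is there a complete algebraic invariant for conjugacy?
\item[B.] Which isomorphisms of the invariant are induced by moves?
\item[C.] Is conjugacy decidable?
\end{enumerate}

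Williams \cite{Wi} expressed conjugacy of shifts of finite type as strong shift equivalence and proposed shift equivalence as the answer to A. Kim and Roush refuted this \cite{KR2,KR4} using the sign-gyration theory of \cite{KRW}, and Wagoner \cite{Wa} found an obstruction in $K_2$ of truncated polynomial rings. The passage from irreducible to reducible shifts of finite type is studied in \cite{KR3}. For sofic shifts, the moves are due to Nasu \cite{N}, shift equivalence to Boyle and Krieger \cite{BK}, and its decidability to Kim and Roush \cite{KR1}. Question C is recorded as open, even for shifts of finite type, in \cite{BD,BS}.

We answer the three questions for a class defined by a condition on groups, with no restriction on irreducibility, period or entropy. A sofic shift is \emph{quasi-aperiodic} if no nontrivial subgroup of its syntactic semigroup consists of classes of words of one and the same length. This condition characterizes the regular languages in $\mathrm{AC}^0$ \cite{BCST}. It holds for shifts of finite type, for all sofic shifts with star-free language, for the even shift, and for all countable sofic shifts.

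To a sofic shift $Y$ we attach a graded category $\K(Y)$, refining the Karoubi envelope of Costa and Steinberg \cite{CS}, and a module $M(Y)$ over it, a relative of the dimension module of \cite{BK}. Each periodic point determines an object of $\K(Y)$, its \emph{stalk}. Each regular $\mathcal J$-class $J$ of $\K(Y)$ determines a mixing shift of finite type, on which we define a \emph{sign-gyration class} $\sg_J$ with values in a finite group. Definitions are in Sections \ref{s:graphs} and \ref{s:sg}.

\begin{theor}\label{t:main}
Let $Y$ and $Y'$ be quasi-aperiodic sofic shifts. For every sufficiently large $N$, the following are equivalent.
\begin{itemize}
\item[(i)] $Y$ and $Y'$ are conjugate.
\item[(ii)] Under some graded equivalence $\K(Y)\simeq\K(Y')$, the canonical presentations of $Y$ and $Y'$ are related by moves.
\item[(iii)] Under some graded equivalence $\K(Y)\simeq\K(Y')$, there are a positive isomorphism $\phi\colon M(Y)\to M(Y')$ and a shift-commuting, stalk-preserving bijection $\beta$ between the points of period at most $N$, such that $\sg_J(\phi,\beta)=0$ for every regular class $J$.
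\end{itemize}
Every pair $(\phi,\beta)$ as in {\rm(iii)} is induced by moves, and {\rm(i)} implies {\rm(iii)} for all $N$.
\end{theor}

\begin{theor}\label{t:decide}
Conjugacy of quasi-aperiodic sofic shifts is decidable. In particular, strong shift equivalence of arbitrary square matrices over $\Z_+$ is decidable.
\end{theor}

By \cite{CR} and \cite{BD}, this also decides, for finite graphs without sinks or sources, diagonal-preserving gauge-equivariant stable isomorphism of the $C^*$-algebras and graded Morita equivalence of the Leavitt path algebras.

The proof descends through the $\mathcal J$-classes. Section \ref{s:lift} shows that moves made modulo an ideal can be used in the whole category. A null class is then handled by convexity (Section \ref{s:null}). For a regular class (Section \ref{s:reg}) we show that certain matrices with negative coefficients still present shifts. This lets us work with convergent power series and return to polynomials by approximation.

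We use the polynomial presentations of Boyle and Wagoner \cite{BW}, the matching of loops of Boyle, Buzzi and G\'omez \cite{BBG}, and a rounding argument of the kind used by Harbater \cite{H}. The idea of following a path by small moves comes from the path method in \cite{BKR}. We do not treat arbitrary sofic shifts, where the $NK_1$ obstructions of \cite{BS2} should also be expected.

\section{Graphs and their shifts}\label{s:graphs}

Morphisms are composed from left to right, and matrices act on rows.

\subsection{The syntactic category}

\begin{defin}
Let $Y$ be a sofic shift and $S$ its syntactic semigroup: the nonempty words modulo having the same admissible contexts, with the forbidden words as zero. Call $(s,n)\in(S\setminus\{0\})\times\Z$ \emph{eventual} if $s$ is the class of a word of length $n+k!$ for all large $k$. The objects of $\K(Y)$ are the nonzero idempotents of $S$. The morphisms from $e$ to $f$ are zero and the eventual pairs $(s,n)$ with $s=esf$. We call $n$ the \emph{degree}.
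\end{defin}

A \emph{graded equivalence} is a degree-preserving equivalence whose image meets every isomorphism class formed with isomorphisms of degree zero.

The lengths of the words in an element of $S$ form an eventually periodic set. If $\omega$ is a common period, the morphisms $(e,\omega)$ form a central automorphism $\pi$, and there are finitely many morphisms modulo $\pi$. Hence every endomorphism has a power $\pi^k\epsilon$ with $\epsilon$ idempotent. Nonzero idempotents split. Rotating a word shows that each object is the source of isomorphisms of all degrees. Quasi-aperiodicity says precisely that \emph{automorphisms of degree zero are trivial}. We fix such a category $\K$.

An \emph{ideal} is a set of morphisms containing the zeros and closed under composition on both sides. Two nonzero morphisms are in the same \emph{class} (that is, $\mathcal J$-class) if they generate the same ideal. The classes form a finite partially ordered set. A class is \emph{regular} if it contains an identity. Otherwise it is \emph{null}, and contains no product of two of its elements.

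Fix $x$ in a class $J$, choosing an identity if $J$ is regular, and put $R=x\K\cap J$ and $L=\K x\cap J$. The usual theory of Green's relations \cite[Appendix A]{RS} applies, because endomorphisms have idempotent powers up to $\pi$. Thus $\K$ acts on $R\cup\{0\}$ from the right and on $L\cup\{0\}$ from the left, with products outside $J$ read as zero. The Sch\"utzenberger group $\Gamma$ acts freely on $R$ and $L$, commuting with $\K$, and
\begin{equation}\label{e:rees}
J=L\times_\Gamma R .
\end{equation}
An element of $\Gamma$ of degree zero is multiplication by an endomorphism $u$ of degree zero. It is then also multiplication by $\epsilon u$, where $\epsilon$ is the idempotent power of $u$. As $\epsilon u$ is an automorphism of the image of $\epsilon$, the element is trivial. So $\Gamma$ is infinite cyclic. Its generator of positive degree is denoted by $\tau$, and this degree by $d_J$.

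\subsection{Presentations and moves}

A \emph{left} (\emph{right}) \emph{$\K$-set} is a contravariant (covariant) functor to graded pointed sets, respecting degrees and zeros, and finite modulo $\pi$. We identify objects of $\K$ with the left $\K$-sets they represent.

\begin{defin}
A \emph{presentation} $A$ is a finite graph with a left $\K$-set $X_v$ at each vertex and a nonzero homogeneous map of degree at least $0$ on each edge, with no closed path of degree $0$. It is \emph{proper} if every $X_v$ is an object of $\K$. We identify $A$ with its matrix of formal sums of labels. The shift $Y_A$ consists of the bi-infinite paths whose finite subpaths have nonzero labels, parametrized by $\Z$ so that an edge of degree $m$ takes time $m$. The module $M(A)$ is the cokernel of $I-A$ on $\bigoplus_v\Z X_v$, where base points count as zero.
\end{defin}

The \emph{canonical presentation} of $Y$ has one vertex, carrying $e\mapsto\{\text{eventual }(s,n):s\in eS\}\cup\{0\}$, and a loop of degree one for each letter, acting by right multiplication. Its shift is $Y$, because the class of any long word factors through an idempotent. Its module is $M(Y)$.

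A \emph{row move} at an edge $x$ from $i$ to $j\ne i$ replaces $x$ by the nonzero products $xa$, where $a$ runs through the edges leaving $j$. A \emph{column move} replaces it by the products $ax$ with $a$ entering $i$. These moves multiply $I-A$ on the left or right by an elementary matrix. An \emph{equivalence} is a chain of moves, inverse moves, and additions or deletions of isolated vertices. It induces a conjugacy of shifts and an isomorphism of modules. Subdividing an edge $xa$ at a new vertex, eliminating a vertex without loops, and splitting a vertex are equivalences. So is passing from a product $PQ$ to $QP$, as one sees by eliminating either half of $\sm0PQ0$.

The same definitions over the monoid $\{t^m\}$ give \emph{ordinary} presentations, which are matrices over $\Z_+[t]$. They present shifts of finite type, and $M$ is the dimension module. Every conjugacy is induced by an equivalence, and the induced order isomorphism of dimension modules depends only on the conjugacy \cite{BW,LM}.

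\begin{propo}\label{p:nec}
If $Y$ and $Y'$ are conjugate, their canonical presentations are equivalent under some graded equivalence $\K(Y)\simeq\K(Y')$.
\end{propo}

\begin{proof}
Every conjugacy is a composition of bipartite codes \cite{N}. So we may assume that $Y$ and $Y'$ are the two ways of pairing letters in a shift whose letters alternate between two alphabets. Give these alphabets degrees $0$ and $1$, and form the graded category of this shift. It contains $\K(Y)$ and $\K(Y')$ as full subcategories. Rotating a word by a letter of degree zero shows that both inclusions are graded equivalences. The two alphabets give sums $P,Q$ of maps between the two canonical $\K$-sets, and the canonical presentations are $PQ$ and $QP$.
\end{proof}

\begin{lemma}\label{l:elim}
Let $\fa$ be an ideal and $V$ a set of vertices of $A$. Suppose the label of every long path inside $V$ is zero or factors through an object whose identity is in $\fa$. Then an equivalence replaces $V$ by vertices carrying such objects, and the only new edges between the remaining old vertices are paths through $V$.
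\end{lemma}

\begin{proof}
Treat the vertices $v\in V$ one at a time. Let $x$ be a loop at $v$, with $x^k=\pi^j\epsilon$. Subdivide it as $x\cdot1$ at a new vertex $v'$. Make a row move at the edge $1$, and then $k-1$ row moves at the edge from $v$ to $v'$. Now the loop $x$ sits at $v'$, the only other edge entering $v'$ is $x^k$, and every other edge $a$ leaving $v$ has been supplemented by $xa,\dots,x^{k-1}a$.

Replacing $X_{v'}$ by the union of the images of the incoming edges is a passage from $PQ$ to $QP$. After $k$ such steps $X_{v'}$ is the image of $\epsilon$, which is zero or an object of the required kind.

Always choose $x$ to be a product of as few original loops as possible. After finitely many rounds all loops at $v$ are long products. Subdivide them at objects of the required kind, and eliminate $v$.
\end{proof}

Call a presentation \emph{tight} if it is equivalent to the canonical presentation of a shift with category $\K$. By the lemma, each such shift has a proper tight presentation.

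\subsection{Covers and stalks}

Let $\cS$ be a right $\K$-set with an automorphism $\tau$ of degree $d>0$. The \emph{cover} $A_\cS$ is an ordinary presentation. Its vertices, called \emph{states}, are the elements of the sets $\cS\otimes_\K X_v$ with degree in $[0,d)$. It has an edge $t^k$ from $b$ to $b'$ for each edge $a$ with $ba=\tau^kb'$. A point of the cover is thus a point of $Y_A$ together with compatible nonzero elements at its vertices, the one at time $m$ having degree $m$. The dimension module is $\Z\cS\otimes M(A)$, and a move on $A$ gives a chain of moves on $A_\cS$.

For a class $J$, the set $R\cup\{0\}$ gives the \emph{right cover} $A_J$. If $A$ is proper, $L\cup\{0\}$ gives a \emph{left cover} in the same way. An isomorphism $\phi\colon M(A)\to M(B)$ induces isomorphisms $\phi_J$ between the dimension modules of $A_J$ and $B_J$. We call $\phi$ \emph{positive} if $\phi_J$ is an order isomorphism for every regular $J$.

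Let $y$ be a periodic point of a tight presentation, at a vertex at time $m$. A closed path following $y$ from there has label $\pi^k\epsilon$. An object receiving an isomorphism of degree $-m$ from the image of $\epsilon$ is the \emph{stalk} $c_y$. It exists for the canonical presentation, and moves preserve it up to an isomorphism of degree zero, which is unique. The class of its identity is the \emph{type} of $y$. The fibre of $A_\cS$ over $y$ is the degree zero part of $\cS(c_y)$. Hence a shift-commuting, stalk-preserving bijection $\beta$ of periodic points lifts canonically to bijections $\beta_J$ of the fibres in the covers, and any equivalence inducing $\beta$ induces $\beta_J$. A point of type $J$ has exactly one lift to $A_J$, and its period is $d_J$ times that of the lift.

\begin{lemma}\label{l:tight}
Let $A$ be proper and tight, and let $J$ be a class.
\begin{itemize}
\item[(i)] The right and left covers each have exactly one strongly connected component containing a cycle, the \emph{main component}, and it is aperiodic.
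\item[(ii)] Some point of $Y_A$ has all its long central subpaths labelled in $J$.
\end{itemize}
\end{lemma}

\begin{proof}
In the canonical presentation every object is a stalk. Moreover, let $\gamma,\gamma'$ be closed paths with idempotents $\epsilon,\epsilon'$, and let $s$ be a nonzero morphism between their images. Then for all large $k$ we have $\pi^ks=\epsilon\delta\epsilon'$ for some path $\delta$. Both properties pass to $A$, since moves only regroup the edges of $\gamma^\infty\delta\gamma'^\infty$. This gives (ii), and also a cycle in each cover.

If $b,b'$ are states on cycles, each $\tau^jb'$ equals $bs$ for such an $s$. So there are paths from $b$ to $\pi^k\tau^jb'$ for all large $k$. Since $\pi$ acts as a power of $\tau$, there are paths of all large lengths from $b$ to $b'$. The left cover is symmetric.
\end{proof}

\section{Moves modulo an ideal}\label{s:lift}

Let $\fa$ be an ideal. For proper $A$, let $A/\fa$ be obtained by deleting the edges in $\fa$ and the vertices with identity in $\fa$. Let $Y_A^\fa$ be the subshift of points with no subpath labelled in $\fa$.

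\emph{Moves modulo $\fa$} are defined as before, between proper presentations, with products in $\fa$ discarded. We now also allow a move at a loop $x$ with $x^2\in\fa$. A chain of such moves induces a conjugacy of the shifts $Y^\fa$, an isomorphism of the modules $M/\fa M$, and equivalences of all covers with $\cS\fa=0$. Taking for $\cS$ the representable sets modulo $\fa$, we see that the conjugacies of the covers determine the module isomorphism.

An inverse move modulo $\fa$ need not be possible in $A$, since the discarded products may be missing. The next result gets around this.

\begin{propo}\label{p:lift}
Let $A,B$ be proper, and let a chain of moves modulo $\fa$ from $A/\fa$ to $B/\fa$ be given. Then $A$ and $B$ are equivalent to proper $A'$ and $B'$ such that $A'/\fa=B'/\fa=F$, all edges of $F$ have degree one, and the identity of $F$ induces the same maps as the chain on $Y^\fa$ and $M/\fa M$. Given compact subsets of $Y_A\setminus Y_A^\fa$ and $Y_B\setminus Y_B^\fa$, we may arrange that none of their points is a path in $F$.
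\end{propo}

\begin{proof}
Say that $A$ \emph{carries} $C$ if it has a subgraph $W$ containing all points of $Y_A^\fa$, and a label-preserving graph map $W\to C$ that restricts to a conjugacy $Y_A^\fa\to Y_C^\fa$. Clearly $A$ carries $A/\fa$.

If $C$ is changed by a move modulo $\fa$, we can change $A$ by an equivalence so that it carries the result, compatibly with the conjugacies. For an inverse move at $x$, subdivide each edge of $W$ over one of the products $xa$ (or $ax$). For a move at an edge $x$ that is not a loop, make the same move in $A$ at each edge of $W$ over $x$. Keep in $W$ the edges that lie over edges of the new graph. If $x$ is a loop, first in-split so that the edges over $x$ end at vertices receiving no other edges. Since $x^2\in\fa$, we may drop from $W$ the edges over $x$ that leave these vertices. The remaining edges over $x$ are not consecutive, and we proceed as before.

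So we may assume that $A$ and $B$ carry the same $C$. After further moves, all edges of $C$ have degree one. Colour each edge of $W$ by its image in $C$, and each other edge of $A$ by itself. By repeated out- and in-splitting, split each vertex according to the colours of the next $k$ and the last $k$ edges. Let $F_k$ be the graph whose vertices and edges are the words of $Y_C^\fa$ of lengths $2k$ and $2k+1$, labelled at the middle. For large $k$, such a word determines the middle of its preimage in $Y_A^\fa$. Thus $F_k$ is a subgraph of the split $A$ containing $Y_A^\fa$, and likewise for $B$. For large $k$ it misses the given compact sets.

By compactness there is $l$ such that a path of $2l+1$ edges whose middle edge is outside $F_k$ has its label in $\fa$, in both $A$ and $B$. Split each vertex according to the last $l$ and the next $l$ edges. The vertices for which all these edges lie in $F_k$ span the same graph $F$ on both sides. Let $V$ consist of the other vertices. A path from $F$ through $V$ back to $F$ has its label in $\fa$. A long path inside $V$ is a product of many elements of $\fa$, so it factors through an idempotent of $\fa$. Now apply Lemma \ref{l:elim}. All identifications made were label-preserving and compatible with the given chain, so the conjugacies of the covers are the given ones.
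\end{proof}

\section{The sign-gyration class}\label{s:sg}

We refer to \cite[Chapter III]{We} for Steinberg groups and $K_2$. Matrices are extended by the identity. A unitriangular matrix, for any ordering of the indices, has a canonical lift to $\St$. A pair $g=(p,q)\in\St^2$ with image $(P,Q)$ acts by $gT=PTQ^{-1}$ and induces an isomorphism of cokernels. We use $K_1(\Z[t])=\{\pm1\}$, $K_2(\Z[t])=K_2(\Z)$, and the following consequences of \cite{GR} (see also \cite{AGH}) and the Dennis--Stein relations \cite[III.5.11]{We}.
\begin{itemize}
\item[(K1)] For $m\ge2$, the map $K_2(\Z[t]/t^m)\to K_2(\Z[t]/t^{m-1})$ is onto. Its kernel has order $m$ and is generated by $[x_{12}(t),x_{21}(t^{m-1})]$.
\item[(K2)] If $t^{m+1}$ divides $bc$, then $x_{12}(b)$ and $x_{21}(c)$ commute modulo $t^m$.
\end{itemize}

Every isomorphism between the dimension modules of ordinary presentations is induced by some $g\in\St(\Z[t])^2$. Indeed, if $X$ and $X'$ represent it and its inverse on generators, then
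\begin{equation}\label{e:fitting}
\sm I0{-X'}I\sm IX0I
\end{equation}
induces it from the cokernel of $T\oplus I$ to that of $I\oplus T'$. What remains is a left multiplication by an invertible matrix, which has determinant $1$, as one sees at $t=0$.

Let $\Lambda$ be a localization of $\Z[t]$ inside $\Z[[t]]$, and let $T$ be a matrix over $\Lambda$ with $\det T(0)=1$. Let $\Sigma(T)$ be generated by the pairs
\[
u(X)=(x_{12}(TX),x_{12}(X)),\qquad l(X)=(x_{21}(X),x_{21}(XT)),
\]
written in blocks at least as large as $T$, and the pairs $(w,w)$ where $w$ involves only indices beyond $T$. These fix $T$ and its cokernel pointwise. For $(p,q)$ fixing $T$, let $\kappa_m(p,q)=p\,({}^Tq)^{-1}\in K_2(\Z[t]/t^m)$, using the conjugation action of $\operatorname{GL}$ on $\St$. This homomorphism vanishes on $\Sigma(T)$ and is unchanged by transport to another matrix in the orbit of $T$.

\begin{lemma}\label{l:stab}
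If $g\in\St(\Lambda)^2$ fixes $T$ and induces the identity on its cokernel, then $g\in(\kappa,1)\Sigma(T)$ for some $\kappa\in K_2(\Lambda)$.
\end{lemma}

\begin{proof}
We have $Q=I+ZT$ and $P=I+TZ$ for some $Z$. The first matrix of $u(-ZP)l(-P^{-1})u(Z)l(I)$ is $P\oplus P^{-1}$. Multiplying by a pair $(w,w)$ gives an element of $\Sigma(T)$ with first matrix $P$, and hence with second matrix $Q$. Finally, $(\kappa,\kappa)\in\Sigma(T)$ for all $\kappa\in K_2(\Lambda)$.
\end{proof}

Fix $n\geq1$ and a shift of finite type. List its orbits of period at most $n$, with periods $m_1,\dots,m_k$, and choose a base point on each. An ordinary presentation is \emph{standard} if these orbits are disjoint simple cycles and the $i$th base point is at vertex $i$ at time $0$. Subdivisions, splittings and row and column moves make any presentation standard, even with the cycles being loops.

Let $T=I-A$ be standard, and order its vertices so that each base vertex follows the other vertices of its cycle. Gaussian elimination over $\Z[[t]]$ gives $T=LDU$. Modulo $t^{n+1}$, the matrix $D$ has $1-t^{m_i}$ at the base vertices and $1$ elsewhere. Put $\widetilde T=\widetilde LD\widetilde U$ in $\St\rtimes\operatorname{GL}$ over $\Z[t]/t^n$.

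This does not depend on the order. Exchanging two consecutive vertices changes it by a commutator of $x_{12}(b)$ and $x_{21}(c)$, where $bc$ counts closed paths through both vertices that avoid all later ones. These paths have degree greater than $n$, so (K2) applies. Consequently, a row or column operation that is lower or upper triangular, respectively, for some allowed order carries $\widetilde T$ to the corresponding element for the new presentation.

\begin{defin}
Let $\psi$ be an isomorphism between the dimension modules of two shifts of finite type, and $\beta$ a shift-commuting bijection between their points of period at most $n$. Fix base points on the first side and transport them by $\beta$. Choose standard $T,T'$ and $(p,q)\in\St(\Z[t])^2$ carrying $T$ to $T'$ and inducing $\psi$. Put
\[
\sg_n(\psi,\beta)=p\,\widetilde T\,q^{-1}\,\widetilde{T'}^{-1}\in K_2(\Z[t]/t^n)/K_2(\Z).
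\]
In Theorem \ref{t:main}, $\sg_J(\phi,\beta)=\sg_n(\phi_J,\beta_J)$ with $n=\lfloor N/d_J\rfloor$, read as $0$ if $n=0$.
\end{defin}

\begin{propo}\label{p:sg}
For fixed base points, $\sg_n$ is well defined and additive under composition. It vanishes on pairs induced by a conjugacy.
\end{propo}

\begin{proof}
For fixed $T,T'$ it is well defined by Lemma \ref{l:stab}, and additivity is clear. It remains to prove the last claim, which also gives independence of $T,T'$.

An edge off the marked cycles that has degree zero does not join two vertices of one such cycle. Hence row moves at these edges preserve $\widetilde T$. So do eliminations of non-base vertices without loops, subdivisions, and splittings, where the copy lying on a marked cycle keeps the old name. We may therefore assume that all edges have degree one. By the proof of the decomposition theorem \cite[\S7.1]{LM}, a conjugacy is a sequence of splittings followed by amalgamations. Splitting keeps the marked cycles disjoint, and the base vertices from the two ends agree in the middle.
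\end{proof}

\section{Classification over a null class}\label{s:null}

In this section and the next, $J$ is maximal among the classes in an ideal $\fa$, and $\fb=\fa\setminus J$. The presentations $A,B$ are proper and tight, $A/\fa=B/\fa=F$ has all edges of degree one, and $\phi\colon M(A)\to M(B)$ is an isomorphism that is the identity modulo $\fa$. \emph{We compute modulo $\fb$.} An isomorphism is \emph{realized} if it is induced by a chain of moves modulo $\fb$ that leaves $F$ in place.

\begin{propo}\label{p:null}
Suppose $J$ is null, and in both $A$ and $B$ some point as in Lemma \ref{l:tight}(ii) is not a path in $F$. Then $\phi$ is realized.
\end{propo}

\begin{proof}
Write $A=F+H$ and $B=F+H'$. A \emph{chip} is a matrix with a single nonzero entry, which is an element of $J$. Let $a$ and $b$ denote left and right multiplication by $F$ on combinations of chips. Column and row moves replace a chip $x$ by $ax$ and $bx$, and are allowed at loops too.

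The isomorphism $\phi$ is induced by right multiplication by some $I+q$, where $q$ is a combination of chips, and
\[
H-H'\equiv(1-a)q\pmod{\operatorname{im}(1-b)}.
\]
Only the class of $q$ modulo $\operatorname{im}(1-b)$ matters. A column move at $x$ induces $I+x$, and a row move induces the identity. Replacing $bx$ by $ax$ is an inverse row move followed by a column move; call this a \emph{slide} by $x$.

Applying $b$ repeatedly, we make $H,H'$ homogeneous of the same degree and $q$ homogeneous of degree one less. A homogeneous element of $\operatorname{im}(1-b)$ is killed by a power of $b$, so we may assume
\begin{equation}\label{e:slide}
H-H'=(b-a)q .
\end{equation}
We may apply $a$ or $b$ to the whole triple $(H,H',q)$. We need slides and inverse slides from $H$ to $H'$ with signed sum $q$.

By \eqref{e:rees}, a chip consists of a state of the left cover, a state of the right cover and a degree. The operators $a$ and $b$ advance the two states. Call a chip \emph{live} if both states are in the main components. After applying a large power of $ab$, every chip occurring is live or is killed by a power of $ab$. We may disregard the latter: a solution for the live parts becomes an exact solution after a further power of $ab$. By hypothesis, $H$ and $H'$ contain live chips. The \emph{phase} of a chip is the degree of its left state modulo $d=d_J$. It is preserved by $b$ and increased by $1$ under $a$.

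Suppose both main components are cycles. They are aperiodic, so in each degree there is one live chip of each phase, and a slide moves a chip one step around $\Z/d$. By \eqref{e:slide}, $H$ and $H'$ have equally many chips, so some slides lead from $H$ to $H'$. Their sum differs from $q$ by a multiple of a full turn, which we correct by sending a chip around.

Otherwise, for a live chip $x$, all coefficients of $(ab)^kx$ at live chips of its phase and degree tend to infinity with $k$. Before arranging \eqref{e:slide}, we can thus produce many live chips in $H$ and $H'$ and apply different powers of $a$ to them, so that all phases occur. After a large power of $ab$, all coefficients of $H$ and $H'$ at live chips of their degree then exceed any prescribed constant. As $s$ runs from $0$ to $1$, the vector $H-(b-a)\lfloor sq\rfloor$ stays within a bound depending only on $F$ of $(1-s)H+sH'$. Changing the coordinates of $\lfloor sq\rfloor$ one unit at a time gives the required slides.
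\end{proof}

\section{Classification over a regular class}\label{s:reg}

Now let $J$ contain the identity of the object $e$. We write $t$ for $\tau$ and divide all degrees by $d_J$, so the nonzero endomorphisms of $e$ are the powers of $t$. Periods are measured in the cover, and $n=\lfloor N/d_J\rfloor\ge1$.

\begin{propo}\label{p:reg}
Let $\beta$ be as in Theorem \ref{t:main}, agreeing on $Y_A^\fa$ with the identity of $F$. Suppose that $\phi_J$ is an order isomorphism, that $\sg_J(\phi,\beta)=0$, and that the following hold in both $A$ and $B$.
\begin{itemize}
\item[(a)] Orbits of type $J$ and period at most $n$ exist, and none lies in $F$.
\item[(b)] If $A_J$ has positive entropy, every $m>n$ is the period of an orbit of type $J$ not lying in $F$.
\end{itemize}
If $J$ is a maximal class of $\K$, suppose also that $\fb$ contains all non-maximal classes. Then $\phi$ is realized by a chain that induces $\beta$ on $Y_A^\fb$.
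\end{propo}

\subsection{Preparation}

We change $A$ and $B$ by moves at edges in $J$. By adding isolated vertices, give them the same vertices, and call these \emph{frozen}. New vertices will carry $e$ and are called \emph{free}. Two operations will be used.

First, an edge in $J$ between frozen vertices can be removed. Row moves raise its degree to at least $1$, since a loop in $J$ of smaller degree has square zero. It can then be subdivided at a free vertex, with the second half of positive degree.

Second, a free vertex outside the main component can be removed. On one side it has no long paths, so moves on that side turn it into a sink or a source. Eliminating it then creates no edge.

\emph{Step 1.} Apply the first operation to all edges in $J$. By (a), each orbit of type $J$ and period at most $n$ visits a free vertex. After row moves at the free vertices, these orbits visit only free vertices. Make them loops at distinct free vertices, at base points that correspond under $\beta$. Declare these vertices frozen, add the loops to $F$, and apply the first operation to the other edges in $J$ between frozen vertices. Now every closed path of the cover with degree at most $n$ lies over $F$, and \emph{any} chain leaving $F$ in place induces $\beta$.

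Suppose $A_J$ has zero entropy, so that it presents a single point. Then $J$ is maximal in $\K$. Otherwise $e$ would be a retract of an object in a higher class, and a periodic point with that stalk would give a second point of the cover. The second operation removes all free vertices, so $A=B=F$. Modulo $\fb$ the category is a disjoint union of groupoids. The summand of $M(A)$ belonging to $J$ is determined by the dimension module $\Z$ of $A_J$, on which $\phi_J$ is the identity. So $\phi$ is the identity. From now on the entropy is positive.

\emph{Step 2.} Take a free vertex in the main component. Its first return paths have degrees with greatest common divisor $1$. There are infinitely many of them, since a frozen cycle avoids the vertex. By row moves, turn finitely many of them into loops that generate orbits of all periods above some $n_1$. Turn one more, of degree greater than $n_1$, into a loop, and subdivide it at a new free vertex $0$. Remove the free vertices outside the main component. The complement of $0$ in the cover has a single component $\mathcal C$ containing cycles. It has positive entropy, contains all other free vertices, and contains orbits through free vertices of every period $m>n$.

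Let $\cR$ and $\cL$ be the free $\Z[t]$-modules on the frozen states of the right and left covers. Their elements are rows from $e$ to the frozen vertices and columns from these to $e$. Let $\cR_0$ be spanned by the states reachable within $F$ from a cycle, and define $\cL_0$ symmetrically. After row moves at the edges from free to frozen vertices, and column moves at those from frozen to free vertices, these edges lie in $\cR_0$ and $\cL_0$. We also arrange that all edges have positive degree.

\emph{Step 3.} Let $-\log r$ be the entropy of the right covers. It is also the entropy of the left covers, which have the same first return series at $0$. By Perron--Frobenius theory there is $\rho\in(r,1)$ with two properties. The determinant of the right cover has only the simple zero $r$ in $|t|\le\rho$. All four covers, with the vertex $0$ deleted, have spectral radius less than $1$ at $t=\rho$. Put
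\[
\Lambda=\{x/y: x,y\in\Z[t],\ y(0)=1,\ y\text{ has no zero in }|t|\le\rho\},\qquad
\Big\|\sum x_mt^m\Big\|=\sum|x_m|\rho^m .
\]
This ring is noetherian of dimension at most $2$, and $\Z[t]$ is dense in it. If $\|x\|<1$ then $1+x$ is a unit. If $\|x\|<\rho^m$ then $t^{m+1}$ divides $x$. Inequalities between series are coefficientwise.

The operator $I-F$ is invertible on $\cR\otimes\Lambda$ and $\cL\otimes\Lambda$. For a matrix $T$ with frozen block $I-F$, let $T^\flat$ be the Schur complement of that block. It is a matrix over $\Lambda$ on the free vertices. Put $T_A=I-A$ and $T_B=I-B$. The covers have isomorphic dimension modules, so $\Delta=\det T_A^\flat=\det T_B^\flat$.

\emph{Step 4.} Let $f_A$ be the first return series at $0$. Let $k_m^A$ be the number of orbits of period $m$ in the cover that avoid $0$ and visit a free vertex. Then
\[
1-f_A=\Delta\prod_m(1-t^m)^{-k^A_m},\qquad \sum_m k_m^A\rho^m<\infty .
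\]
If $t^m\le f_A$, row moves at $0$ make $t^m$ a loop, and an out-splitting moves this loop to a new free vertex. This \emph{emission} increases $k^A_m$ by one and replaces $f_A$ by $(f_A-t^m)/(1-t^m)$.

If $k^A$ and $k^B$ agree below $m$, the coefficient of $t^m$ in $f_A-f_B$ is $k^B_m-k^A_m$. Hence emissions can raise both exponents to $k_m=\max(k_m^A,k_m^B)$, for $m=1,2,\dots$ in turn. The return series converge in norm to
\[
f_\infty=1-\Delta\prod_m(1-t^m)^{-k_m}\ \ge0 .
\]
After one additional emission on both sides, included in the numbers $k_m$, the series $f_\infty$ has infinitely many terms. The only zero of $1-f_\infty$ in $|t|\le\rho$ is $r$. So we can choose
\[
c+t^a+t^b\le f_\infty,
\]
where $c\ge0$ is a polynomial with $c(\rho)>1$ whose exponents have greatest common divisor $1$. Put $\theta=(1-c)^{-1}$. By the renewal theorem,
\begin{equation}\label{e:room}
\theta_m\rho^m\to\infty .
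\end{equation}
We perform the emissions for $m\le n'$. The large number $n'$ will be specified later and depends only on the data chosen so far.

\emph{Step 5.} Since $\mathcal C$ has positive entropy, any finite list of states reachable from it can be reached from $0$ by paths through $\mathcal C$, none an initial segment of another, that do not meet $0$ in between. The list may contain repetitions and the vertex $0$ itself. Row moves at $0$ turn these paths into edges. By including extra states of $\mathcal C$, we can repeat this without disturbing the edges already made. We call this, and its analogue for columns, \emph{spreading}.

By row moves at $0$, arrange $c+t^a+t^b\le A_{00}$. Spread to obtain long edges between $0$ and every state on a cycle of $F$, in both covers, and subdivide them at new free vertices. The cokernel of $I-F$ on $\cR$ is generated by the states on cycles, and $t^{-1}$ acts on it as a polynomial in $t$. Hence, after doing the same for $B$, both $T_A$ and $T_B$ have the following property.
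\begin{itemize}
\item[($*$)] Every element of $\cR$ is the frozen part of a polynomial combination of rows, and every element of $\cL$ is that of a polynomial combination of columns.
\end{itemize}

\subsection{The algebraic equivalence}

Call $T$ \emph{admissible} if its frozen block is $I-F$, its two mixed blocks have rows in $\cR_0\otimes\Lambda$ and columns in $\cL_0\otimes\Lambda$, and all entries of $I-T$ have positive degree. With $\nu$ free vertices, let
\[
G_\nu=(\cR_0^\nu\rtimes\St_\nu)\times(\cL_0^\nu\rtimes\St_\nu),\qquad G=\varinjlim G_\nu,
\]
over $\Z[t]$ or $\Lambda$. The first factor adds multiples of rows to free rows, and the second does the same for columns. We call the elementary generators \emph{letters}, and isolated free vertices \emph{spare}. Elements of $G(\Lambda)$ carrying $T$ to $T'$ correspond bijectively to elements of $\St(\Lambda)^2$ carrying $T^\flat$ to $T'^\flat$.

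\begin{lemma}\label{l:tietze}
Some $g_\phi\in G(\Z[t])$ carries $T_A$ to $T_B$ and induces $\phi$. It can be chosen so that its image $(p,q)$ in $\St^2$ satisfies $p\,\widetilde{T_A^\flat}\,q^{-1}=\widetilde{T_B^\flat}$ modulo $t^n$.
\end{lemma}

\begin{proof}
For the moment use $\cR,\cL$ in place of $\cR_0,\cL_0$. By ($*$), the part of each module with source $e$ is spanned over $\Z[t]$ by the free generators. As $\phi$ is the identity modulo $\fa$, it sends each frozen generator to itself plus an $\cL$-combination of free generators. Together with \eqref{e:fitting}, this gives an element of the second factor inducing $\phi$. After applying it we have matrices $T,T'$ with the same row space, so $T'=PT$ with $P$ invertible.

The entries of $P-I=(T'-T)T^{-1}$ factor through $e$. So the frozen rows of $P$ are $I+xy$, where the columns of $x$ form a basis of $\cL$. Comparing frozen blocks and using \eqref{e:rees}, we see that $yT$ has no frozen part. By ($*$), choose $s,s'$ such that $Ts$ and $T's'$ both have frozen rows $x$. The matrices
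\[
(T\oplus I)\sm Is0I\sm I0{yT}I\qquad\text{and}\qquad(T'\oplus I)\sm I{s'}0I
\]
are obtained by elements of the second factor that induce the identity. They have the same row space and the same frozen rows. Hence they differ by an invertible operation on the free rows, which has determinant $1$.

The components in $\cR$ and $\cL$ of the resulting $g_\phi$ lie in $\cR_0$ and $\cL_0$. This is because $T_A,T_B$ are admissible and $F$ is nilpotent on $\cR/\cR_0$ and $\cL/\cL_0$.

Finally, make the frozen parts of the two right covers standard by the same moves. This changes neither the Schur complements nor $(p,q)$. Order the free vertices last. The factors of $\widetilde T$ coming from the other vertices then cancel in the definition of $\sg_J$, which becomes the class of $p\,\widetilde{T_A^\flat}q^{-1}\widetilde{T_B^\flat}{}^{-1}$. By hypothesis this element lies in $K_2(\Z)$, and we absorb it into $p$.
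\end{proof}

\subsection{Presentations with signs}

An \emph{operation} is a left or right multiplication by a unitriangular matrix whose off-diagonal entries are combinations, with any signs, of elements of $J$ of positive degree.

\begin{lemma}\label{l:tri}
An operation carrying $I-C$ to $I-C'$, where $C$ and $C'$ are presentations, is a composition of moves and inverse moves at edges in $J$ that are not loops.
\end{lemma}

\begin{proof}
Consider a left multiplication. Replacing the rows of $C$ by those of $C'$ one at a time, in triangular order, we may assume that only row $i$ changes. It changes to $C_i-y+yC$ for a row $y$ with $y_i=0$. The set of $y$ for which this expression is nonnegative contains $0$ and is closed under coefficientwise maxima. So it suffices to join two distinct members $y\le y'$.

Among the monomials of least degree in $y'-y$, choose one, $x$, whose terminal vertex receives no edge of degree zero from the terminal vertex of another. This is possible because edges of degree zero form no cycle. Then $x$ does not occur in $(y'-y)C$, so it is an edge of $C_i-y+yC$. The row move at $x$ leads to $y+x$, and we continue by induction.
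\end{proof}

A \emph{frame} for a polynomial admissible $T$ is a pair of polynomial matrices $C,D$ such that $C-F$ and $D$ are nonnegative combinations of elements of $J$ of positive degree, and
\[
U=(I-C)(I-D)-T\ge0 .
\]
A frame gives the presentation $\sm CUID$, which contains $F$. Its module is identified with the cokernel of $T$ through the second block.

Let $T'=PT$ be an operation, with frames $(C,D)$ and $(C',D)$. The two presentations are related by the left operation $\sm PW0I$, where $W=P(I-C)-(I-C')$. Similarly, if $T'=TQ$ with frames $(C,D)$ and $(C,D')$, they are related by the right operation $\sm IW0Q$, where $W=(I-D)Q-(I-D')$. By Lemma \ref{l:tri}, the induced isomorphisms are realized. This includes the cases $P=I$ and $Q=I$. If $T=I-E$ with $E\ge C$, then $(C,0)$ is a frame, and eliminating the second block returns $E$.

Call a row or column \emph{ample} if it is nonnegative of positive degree and its support consists of all the free vertices under consideration and all basis states of $\cR_0$, respectively $\cL_0$. A \emph{chart} is a pair consisting of an ample polynomial column $\xi$ and row $\eta$ with $\xi_0=t^a$ and $\eta_0=t^b$. Let $e_0$ be the unit column at $0$. An admissible $T=I-E$ \emph{lies in} the chart if
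\begin{equation}\label{e:chart}
E\ \ge\ F+c\,e_0e_0^*+\xi e_0^*+e_0\eta-\xi\theta\eta .
\end{equation}
By \eqref{e:room} and the integrality of coefficients, \emph{this is an open condition on admissible matrices over $\Lambda$}.

Let $T$ be polynomial and lie in the chart. Put $C=F+c\,e_0e_0^*+\xi e_0^*$, and let $D$ be the part of $e_0\theta\eta$ of degree less than a large $K$. Below degree $K$, the inequality $U\ge0$ is \eqref{e:chart}. From degree $K$ on, $U$ agrees with $CD\ge0$. So $(C,D)$ is a frame. Write $\langle T\rangle$ for its presentation. The preceding discussion proves the following.

\begin{lemma}\label{l:chart}
Up to chains realizing the evident isomorphisms, $\langle T\rangle$ is independent of $K$, is unchanged by operations between polynomial matrices in one chart, and is the same for two charts containing $T$ that differ only in $\xi$ or only in $\eta$. If $E\ge F+c\,e_0e_0^*+\xi e_0^*+e_0\eta$, then $\langle I-E\rangle$ is $E$.\qed
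\end{lemma}

\subsection{Approximation}

Consider sequences of polynomial words of fixed length whose letters converge over $\Lambda$, viewed as sequences of pairs of matrices. The sequences of letters tending to $0$ generate a normal subgroup. The only case needing comment is conjugation of $x_{ij}(y_k)$, with $y_k\to0$, by $x_{ji}(z_k)$. Here we write $y_k=t^{l_k}y'_k$ with both factors tending to $0$, and express $x_{ij}(y_k)$ as a commutator through a third index.

Modulo this subgroup the defining relations of $G_\nu(\Lambda)$ hold. So each $g\in G_\nu(\Lambda)$ has a sequence $g_k$ of polynomial \emph{approximants}, unique up to left multiplication by words of fixed length in letters tending to $0$.

Suppose $gT_A$ lies in a chart. Call $g$ \emph{good in the chart} if, for all large $k$, the isomorphism $M(A)\to M(\langle g_kT_A\rangle)$ induced by $g_k$ is realized. By openness and Lemma \ref{l:chart}, this does not depend on the approximants. It is also unchanged when $g$ is multiplied on the left by an operation in $G_\nu(\Lambda)$ that stays in the chart.

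An admissible matrix $T=(1-f)\oplus(I-Z)$, with first summand at the vertex $0$, is \emph{split} if $f$ satisfies the $(0,0)$ entry of \eqref{e:chart}, $Z\ge0$, and $(I-Z)^\flat$ is invertible over $\Lambda$. For a row $u$ and a column $w$, an operation on row $0$ and one on column $0$ form an element $\gamma(u,w)$ with
\[
\gamma(u,w)T=I-\begin{pmatrix}f-u(I-Z)^{-1}w&u\\w&Z\end{pmatrix}.
\]
Call $(u,w)$ a \emph{coupling} if $u,w$ are ample and the new $(0,0)$ entry still satisfies \eqref{e:chart}. By openness, ample pairs of small norm are couplings. The coupled matrix lies in every chart with $\xi\le w$ and $\eta\le u$ away from $0$.

If $gT_A=T$, goodness of $\gamma(u,w)g$ does not depend on that chart, by Lemma \ref{l:chart}. Nor does it depend on the coupling. For small $(u',w')$ we may pass through
\[
(u,w),\quad(u+u',w),\quad(u',w),\quad(u',w+w'),\quad(u',w'),
\]
and each step is an operation within a chart. We call $g\in G(\Lambda)$ \emph{good} if $gT_A$ is split and $\gamma(u,w)g$ is good for all large $\nu$.

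Write $T_A=\gamma(u_A,w_A)T$ with $T$ split, and put $h_A=\gamma(u_A,w_A)^{-1}$. Define $h_B$ likewise. For any $\nu$, spreading makes row and column $0$ of $A$ ample, where the spare vertices are used to subdivide additional loops at $0$. These moves change only $u$ and $w$. By the last statement of Lemma \ref{l:chart}, $h_A$ is good. The same argument for $B$, with constant approximants, shows:
\begin{equation}\label{e:goal}
\text{if $h_Bg_\phi$ is good, then $\phi$ is realized.}
\end{equation}

Let $\Sigma\subseteq G(\Lambda)$ correspond to $\Sigma(T_A^\flat)$. \emph{If $g$ is good, so is every element of $g\Sigma$.} Indeed, the product of the determinants of $I-F$ on $\cR$ and $\cL$ is a unit of $\Lambda$, so its polynomial multiples are dense. When the entries of $X$ are such multiples, $u(X)$ and $l(X)$ correspond to polynomial elements of $G$. These fix $T_A$ and induce the identity on $M(A)$, and they serve as approximants.

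\subsection{Passages}

A \emph{passage} from a split $T$ to a split $T'$ is an element $h\in G(\Lambda)$ with $hT=T'$ such that, whenever $gT_A=T$, the element $g$ is good exactly when $hg$ is. Passages form a groupoid. A word is \emph{$\delta$-small} if the norms of its letters have sum less than $\delta$.

\begin{lemma}\label{l:pass}
The following are passages, whenever they join split matrices.
\begin{itemize}
\item[(i)] Operations in $G(\Lambda)$ with nonnegative entries not involving the vertex $0$, and even permutations of the other free vertices.
\item[(ii)] Pairs of $\delta$-small words with diagonal images, on the vertex $0$ and four other free vertices, provided $\|f-f_\infty\|<\delta$ and these four vertices form a diagonal direct summand of $Z$ with entries of norm less than $\delta$.
\end{itemize}
Here $\delta>0$ depends only on $\rho,f_\infty,c,a,b$.
\end{lemma}

\begin{proof}
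(i) A nonnegative row operation $P$ satisfies $P\gamma(u,w)=\gamma(u,Pw)P$ in $G(\Lambda)$. It preserves the $(0,0)$ entry, and $Pw\ge w$, so it stays in a chart. Columns are symmetric, and permutations merely rename vertices.

(ii) Take $u_i=w_i=t^l$ at the four vertices. Here $l$ is fixed so large that their contribution to $u(I-Z)^{-1}w$ is well within the neighbourhood of $f_\infty$ allowed by \eqref{e:chart}. Elsewhere take polynomial entries whose contribution is smaller still. Use the chart given by $w$ and $u$.

Multiply the coupled matrix on both sides by $5\times5$ matrices $P,Q$ near $I$. In the $5\times5$ corner, \eqref{e:chart} persists by openness. In a row $i$ of the corner and a column $j$ outside it, the new entry of $E$ is $P_{i0}u_j$. There \eqref{e:chart} follows from $|P_{i0}-\delta_{i0}|\le\xi_i\theta$, which holds by \eqref{e:room}. The transposed entries are symmetric, and the others are unchanged. None of these conditions depends on the rest of $Z$ or on $\nu$. So for small $\delta$ the letters can be applied one at a time inside the chart.

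The result is $\gamma(u',w')T'$, where $u',w'$ are $u,w$ rescaled by units near $1$. Resetting $u'$ to $u$ and then $w'$ to $w$ stays in the chart, because the $(0,0)$ entry remains near $f_\infty$. Finally, the given pair $h$ has diagonal images, so $h\gamma(u,w)=\gamma(u',w')h$.
\end{proof}

Every matrix of $\operatorname{SL}_5(\Lambda)$ sufficiently near $I$ is the image of a $\delta$-small word. By Gaussian elimination it suffices to treat $\operatorname{diag}(v,v^{-1})$. Write $v=1+yz$ with $y$ a power of $t$ and both $y,z$ small. This matrix is then the image of
\[
x_{21}(-z/v)\,x_{12}(y)\,x_{21}(z)\,x_{12}(-y/v).
\]

\begin{lemma}\label{l:small}
For each $\delta>0$ there is $m$ such that every $\kappa\in K_2(\Lambda)$ that is trivial modulo $t^m$ is a product of elements of $K_2(\Lambda)$ given by $\delta$-small words in five indices.
\end{lemma}

\begin{proof}
Let $m=2l$. For commutative noetherian rings of dimension at most $2$, the kernel of $\St_5\to\operatorname{SL}_5$ maps isomorphically onto $K_2$ \cite{vdK}. So $\kappa$ lies in the normal closure in $\St_5(\Lambda)$ of the letters from $t^{2l}\Lambda$. This normal closure is generated by the conjugates of $x_{ij}(y)$, for $y\in t^{2l}\Lambda$, by letters $x_{ji}(z)$ \cite{T}. Write $x_{ij}(y)=[x_{ik}(t^l),x_{kj}(y/t^l)]$ and conjugate each factor. It follows that $\kappa$ is a word in letters from $t^l\Lambda$. Splitting letters, we may assume that each has norm at most $\rho^l$.

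Let $I=g_0,g_1,\dots,g_k=I$ be the partial products, as matrices. Choose $0=s_0<\dots<s_q=1$ so finely that, in the grid of real power series matrices $g_i(s_jt)$, neighbours $g,g'$ satisfy $\|g^{-1}g'-I\|=O(\rho^l)$. Here and below the constants depend only on $\rho$. Three sides of the grid consist of identity matrices.

Each interior matrix $g$ is congruent to $I$ modulo $t^l$. Choose real matrices $h_j$ with entries in $[0,1)$, inductively, so that $g(I+\sum_{j\ge l}h_jt^j)$ has integer coefficients. Truncate this product at a high degree, and divide its first column by its determinant, which is $1+O(\rho^l)$. We obtain $\bar g\in\operatorname{SL}_5(\Lambda)$ with $\|g^{-1}\bar g-I\|=O(\rho^l)$.

For large $l$, every edge of the rounded grid can thus be labelled by a $\delta/4$-small word. On the boundary we use the original letters and empty words. Each square then gives a $\delta$-small word in the central subgroup $K_2(\Lambda)$, and $\kappa$ is the product of these words.
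\end{proof}

\subsection{Proof of Proposition \ref{p:reg}}

Take $\delta<\rho^n$ as in Lemma \ref{l:pass}. We now specify $n'$. It is to exceed the degree of $c+t^a+t^b$ and the number $m$ of Lemma \ref{l:small}. It is also to make $\sum_{m>n'}k_m\rho^m$ so small that Lemma \ref{l:pass}(ii) applies to the transfers below.

\emph{A common diagonal form.} Start from the split matrix $h_AT_A$. Gaussian elimination uses nonnegative operations, so passages turn $Z$ into the direct sum of $F$ and a diagonal matrix. Suppose a diagonal entry is $t^m+z$ with $z\ge0$, so that $m>n\geq1$. Using a spare vertex, we have passages of type (i)
\[
\begin{pmatrix}t^m+z&0\\0&0\end{pmatrix}\leftarrow
\begin{pmatrix}z&t\\t^{m-1}&0\end{pmatrix}\to
\begin{pmatrix}z&zt\\t^{m-1}&t^m\end{pmatrix}\to
\begin{pmatrix}z/(1-t^m)&0\\0&t^m\end{pmatrix}.
\]
The outer arrows are Gaussian eliminations, and the middle one is a column move. Taking lowest terms first, we put each orbit of period at most $n'$ that is counted by $k_m$ on a vertex of its own.

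Each remaining diagonal entry of $I-Z$ is a subproduct $y$ of $\prod_{m>n'}(1-t^m)^{k_m}$. We transfer it to the vertex $0$ by a small word for $\operatorname{diag}(y,y^{-1})$. After a permutation we reach
\[
T_*=(1-f_*)\oplus(I-F)\oplus\bigoplus_{m\le n'}(1-t^m)I_{k_m},
\]
where $f_*$ is determined by $\Delta$. We reach the same matrix from $h_BT_B$. Let $h_A'$ and $h_B'$ be the two passages, and put
\[
g=(h'_Ah_A)^{-1}h'_Bh_Bg_\phi ,
\]
which fixes $T_A$. Let $\mathcal P$ be the group of passages from $T_*$ to itself, transported to $T_A$ by the good element $h_A'h_A$. By \eqref{e:goal}, it suffices to prove $g\in\mathcal P\Sigma$.

Modulo $t^{n+1}$, all Schur complements that occurred are standard without marked cycles. Every step was triangular, a permutation, or trivial modulo $t^n$. Hence Lemma \ref{l:tietze} gives $\kappa_n(g)=1$.

\emph{The action on the cokernel.} The cokernel of $T_*^\flat$ is $\Lambda/(1-f_*)$. As $r$ is the only zero of $1-f_*$ in the disc and is simple, evaluation at $r$ embeds this ring in $\mathbb R$. The embedding is a Perron functional of the cover. Our passages send the generator at $0$ to positive multiples of it, and $\phi_J$ is an order isomorphism. So $g$ acts by a positive unit $\alpha$.

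For $v\in\Lambda$ near $1$, conjugation by $\operatorname{diag}(v,v^{-1})$ on $0$ and a spare vertex is a passage of type (ii). It is trivial modulo $t^n$ and acts by $v(r)^{\pm1}$. Using $v=1+t^l$ with $l$ large, we may assume $1\le\alpha<1+r^l$. The greedy expansion gives $\alpha-1=s(r)$, where $s=\sum_{j>l}s_jt^j$ has integer coefficients in $[0,1/r)$.

Choose $v_0\in\Lambda$ with $v_0(r)=\alpha$. The series $(v_0-1-s)/(1-f_*)$ has integer coefficients and converges beyond $\rho$. If $y$ is a long truncation of it, then $v=v_0-(1-f_*)y$ is near $1$ and $v(r)=\alpha$. So we may assume that $g$ acts trivially on the cokernel. By Lemma \ref{l:stab}, $g\in(\kappa,1)\Sigma$, with $\kappa$ trivial modulo $t^n$.

\emph{The class in $K_2$.} Let $n<m\le n'$. By Step 2 we have $k_m\ge1$. On a vertex with loop $t^m$ and a spare vertex, consider the Gaussian eliminations
\[
\begin{pmatrix}t^m&0\\0&0\end{pmatrix}\leftarrow
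\begin{pmatrix}0&t\\t^{m-1}&0\end{pmatrix}\to
\begin{pmatrix}0&0\\0&t^m\end{pmatrix}.
\]
Followed by a permutation, they give an element of $\mathcal P$ that acts trivially on the cokernel. By Lemma \ref{l:stab} it lies in $(\kappa',1)\Sigma$ for some $\kappa'$. Its invariant $\kappa_m$ is
\[
x_{21}(t^{m-1})\,x_{12}(-t)\,x_{21}(-t^{m-1})\,x_{12}(t),
\]
which generates the kernel in (K1). Multiplying $g$ by powers of these elements, for $m=n+1,\dots,n'$ in turn, we make $\kappa$ trivial modulo $t^{n'}$. Lemmas \ref{l:small} and \ref{l:pass}(ii) now give $(\kappa,1)\in\mathcal P$. Hence $g\in\mathcal P\Sigma$. \qed

\section{Classification of sofic shifts and decidability}

\begin{proof}[Proof of Theorem \ref{t:main}]
Statements (i) and (ii) are equivalent by Proposition \ref{p:nec}. For every $N$, (ii) implies (iii) by Proposition \ref{p:sg}.

For the converse, we choose a compact set in each of the two shifts for every class $J$. If $J$ is null, take a point from Lemma \ref{l:tight}(ii). If $J$ is regular, take a cylinder whose label is in $J$, around a periodic point of type $J$. When $A_J$ has positive entropy, Lemma \ref{l:tight}(i) shows that this cylinder meets orbits of type $J$ of every large period in the cover. Let $N$ be so large that this holds for all periods above $\lfloor N/d_J\rfloor$, and that every regular class is the type of an orbit of period at most $N$. Add the orbits of type $J$ and period at most $N$ to the compact set. The set misses $Y^\fa$ whenever $J\subseteq\fa$.

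Given $(\phi,\beta)$, we show for a decreasing sequence of ideals $\fa$ that there are proper presentations, equivalent to the canonical ones, and a chain of moves modulo $\fa$ between them that induces $\phi$ modulo $\fa$ and $\beta$ on $Y^\fa$. This is vacuous for $\fa=\K$. We remove one maximal class $J$ of $\fa$ at a time, taking the maximal classes of $\K$ first.

Proposition \ref{p:lift} provides a common graph $F$ that misses the compact sets for $J$. Proposition \ref{p:null} or \ref{p:reg} then gives the chain modulo $\fa\setminus J$. In the null case there are no new periodic points to consider. When $\fa=0$, a last application of Proposition \ref{p:lift} gives an equivalence inducing $\phi$ and $\beta$.
\end{proof}

\begin{corol}
Countable sofic shifts $Y,Y'$ are conjugate if and only if there is a positive isomorphism $M(Y)\cong M(Y')$ under some graded equivalence $\K(Y)\simeq\K(Y')$.
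\end{corol}

\begin{proof}
Two different words of equal length in a nonzero subgroup would give positive entropy, so the shifts are quasi-aperiodic. Each cover $A_J$ with $J$ regular presents a single point. Hence a periodic point is determined by its stalk, and $\beta$ exists. Each $(\phi_J,\beta_J)$ is induced by the conjugacy between two one-point shifts.
\end{proof}

To prove Theorem \ref{t:decide}, we use the algorithms of Grunewald and Segal \cite{GS}. They decide simultaneous conjugacy of tuples of integer matrices under $\operatorname{GL}_k(\Z)$ and compute generators of the centralizers. Thus they decide isomorphism of lattices over an order and find generators of their automorphism groups.

\begin{lemma}\label{l:alg}
One can decide whether $M(A)\cong M(B)$. Given a computable homomorphism from $\operatorname{Aut}M(A)$ to a finite abelian group, one can compute its image.
\end{lemma}

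\begin{proof}
The group $M=M(A)\oplus M(B)$ is a finite sum of stationary dimension groups, so it is torsion free of finite rank. Put $a=\pi^{-1}$. The generators of degree at most $0$ span a computable lattice $M_0$ with $aM_0\subseteq M_0$ and $M=M_0[a^{-1}]$. Let $C$ be the order of endomorphisms of $M\otimes\mathbb Q$ that commute with $\K$ and preserve $M_0$. Then $E=C[a^{-1}]$ is the endomorphism ring of $M$. Let $\epsilon_A,\epsilon_B\in C$ be the projections, and let bars denote images modulo the radical of $C\otimes\mathbb Q$. Since this radical is nilpotent, $M(A)\cong M(B)$ if and only if $\bar\epsilon_A\bar E\cong\bar\epsilon_B\bar E$.

For either projection $\epsilon$, consider the $\bar C$-lattices $K$ with $K[a^{-1}]=\bar\epsilon\bar E$. Join $K$ and $K'$ if $aK\subseteq K'\subseteq K$. This graph is locally finite, with computable neighbours. It is connected, because any $K'\subseteq K$ is joined to $K$ through the lattices $K'+a^jK$. The orbits of $\operatorname{Aut}(\bar\epsilon\bar E)$ are the isomorphism classes of lattices, and these are finite in number by the Jordan--Zassenhaus theorem.

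Explore the graph until no new class appears. The two modules are isomorphic exactly when the two lists of classes meet. The group $\operatorname{Aut}(\bar\epsilon_A\bar E)$ is generated by the automorphisms of the representatives, together with one isomorphism from each neighbour of a representative to a representative. Lift these generators to $\operatorname{Aut}M(A)$.

It remains to treat $1+\mathfrak n[a^{-1}]$, where $\mathfrak n$ is the intersection of $\epsilon_AC\epsilon_A$ with the radical. Let $k$ be the order of the target group. Each $\mathfrak n^i/k\mathfrak n^i$ is finite, so it maps onto its localization at $a$. By descending induction on $i$, the group $1+\mathfrak n[a^{-1}]$ is generated by $k$th powers and the elements $1+x$, with $x$ running through $\Z$-bases of the powers $\mathfrak n^i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:decide}]
For fixed $N$, condition (iii) of Theorem \ref{t:main} is decidable. There are finitely many graded equivalences up to isomorphism, and finitely many $\beta$. For each graded equivalence, Lemma \ref{l:alg} decides whether an isomorphism $\phi$ exists, and we can then find one.

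Each $\phi_J$ preserves or reverses the order, since the covers are mixing, and we can compute which. We can also compute $\sg_J$. A search finds $(p,q)$. A search through consequences of the Steinberg relations then finds the unique expression of the class given by (K1). On $\operatorname{Aut}M(Y)$, the signs and the classes $\sg_J(\,\cdot\,,\mathrm{id})$ form a homomorphism to a finite abelian group. Its image, given by Lemma \ref{l:alg}, tells us whether $\phi$ can be corrected to satisfy (iii).

Now test (iii) for $N=1,2,\dots$, and in parallel search for a pair of mutually inverse sliding block codes. If the shifts are conjugate, the second search ends. If they are not, Theorem \ref{t:main} shows that some test fails.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGH} V. Angeltveit, T. Gerhardt and L. Hesselholt, \emph{On the $K$-theory of truncated polynomial algebras over the integers}, J. Topol. 2 (2009).
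\bibitem{BCST} D. Barrington, K. Compton, H. Straubing and D. Th\'erien, \emph{Regular languages in $NC^1$}, J. Comput. System Sci. 44 (1992).
\bibitem{BD} B. Bilich and A. Dor-On, \emph{Graded classification of Leavitt path algebras in terms of strong shift equivalence}, arXiv:2609.11834.
\bibitem{BBG} M. Boyle, J. Buzzi and R. G\'omez, \emph{Almost isomorphism for countable state Markov shifts}, J. Reine Angew. Math. 592 (2006).
\bibitem{BKR} M. Boyle, K. H. Kim and F. W. Roush, \emph{Path methods for strong shift equivalence of positive matrices}, Acta Appl. Math. 126 (2013).
\bibitem{BK} M. Boyle and W. Krieger, \emph{Almost Markov and shift equivalent sofic systems}, Lecture Notes in Math. 1342, Springer, 1988.
\bibitem{BS2} M. Boyle and S. Schmieding, \emph{Finite group extensions of shifts of finite type: $K$-theory, Parry and Liv\v{s}ic}, Ergodic Theory Dynam. Systems 37 (2017).
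\bibitem{BS} M. Boyle and S. Schmieding, \emph{Symbolic dynamics and the stable algebra of matrices}, arXiv:2006.01051.
\bibitem{BW} M. Boyle and J. B. Wagoner, \emph{Positive algebraic $K$-theory and shifts of finite type}, in Modern Dynamical Systems and Applications, Cambridge Univ. Press, 2004.
\bibitem{CR} T. M. Carlsen and J. Rout, \emph{Diagonal-preserving gauge-invariant isomorphisms of graph $C^*$-algebras}, J. Funct. Anal. 273 (2017).
\bibitem{CS} A. Costa and B. Steinberg, \emph{A categorical invariant of flow equivalence of shifts}, Ergodic Theory Dynam. Systems 36 (2016).
\bibitem{ERRS} S. Eilers, G. Restorff, E. Ruiz and A. P. W. S{\o}rensen, \emph{The complete classification of unital graph $C^*$-algebras: geometric and strong}, Duke Math. J. 170 (2021).
\bibitem{ERS} S. Eilers, E. Ruiz and A. P. W. S{\o}rensen, \emph{Amplified graph $C^*$-algebras}, arXiv:1110.2758.
\bibitem{GR} S. Geller and L. Roberts, \emph{$K_2$ of some truncated polynomial rings}, Lecture Notes in Math. 734, Springer, 1979.
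\bibitem{GS} F. Grunewald and D. Segal, \emph{Some general algorithms. I: Arithmetic groups}, Ann. of Math. 112 (1980).
\bibitem{H} D. Harbater, \emph{Convergent arithmetic power series}, Amer. J. Math. 106 (1984).
\bibitem{vdK} W. van der Kallen, \emph{Injective stability for $K_2$}, Ann. Sci. \'Ecole Norm. Sup. 9 (1976).
\bibitem{KR1} K. H. Kim and F. W. Roush, \emph{An algorithm for sofic shift equivalence}, Ergodic Theory Dynam. Systems 10 (1990).
\bibitem{KR2} K. H. Kim and F. W. Roush, \emph{Williams's conjecture is false for reducible subshifts}, J. Amer. Math. Soc. 5 (1992).
\bibitem{KR3} K. H. Kim and F. W. Roush, \emph{Topological classification of reducible subshifts}, Pure Math. Appl. Ser. B 3 (1992).
\bibitem{KR4} K. H. Kim and F. W. Roush, \emph{The Williams conjecture is false for irreducible subshifts}, Ann. of Math. 149 (1999).
\bibitem{KRW} K. H. Kim, F. W. Roush and J. B. Wagoner, \emph{Automorphisms of the dimension group and gyration numbers}, J. Amer. Math. Soc. 5 (1992).
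\bibitem{LM} D. Lind and B. Marcus, \emph{An Introduction to Symbolic Dynamics and Coding}, Cambridge Univ. Press, 1995.
\bibitem{N} M. Nasu, \emph{Topological conjugacy for sofic systems}, Ergodic Theory Dynam. Systems 6 (1986).
\bibitem{RS} J. Rhodes and B. Steinberg, \emph{The $\mathfrak q$-theory of Finite Semigroups}, Springer, 2009.
\bibitem{T} J. Tits, \emph{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris 283 (1976).
\bibitem{Wa} J. B. Wagoner, \emph{Strong shift equivalence and $K_2$ of the dual numbers}, J. Reine Angew. Math. 521 (2000).
\bibitem{We} C. Weibel, \emph{The $K$-book}, Amer. Math. Soc., 2013.
\bibitem{Wi} R. F. Williams, \emph{Classification of subshifts of finite type}, Ann. of Math. 98 (1973); errata, 99 (1974).
\end{thebibliography}
\end{document}
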